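\documentclass{amsart}
\usepackage[headings]{fullpage}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\qbinom}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\La}{\Lambda}
\newcommand{\calS}{\mathcal S}
\newcommand{\calO}{\mathcal O}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{On the van der Waerden problem for planar graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The permanent of a doubly stochastic $n\times n$ matrix is at least $e^{-n}$,
and a cubic bipartite graph with $2n$ vertices has at least $(4/3)^n$ perfect
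matchings. Neither base can be improved in general. We determine the optimal
bases for planar graphs. They are (a) $\frac14e^{v_8/2\pi}=0.4479\ldots$ for
permanents and (b) $e^{v_3/\pi}=1.3813\ldots$ for cubic graphs, where $v_8$ and
$v_3$ are the volumes of the regular ideal octahedron and tetrahedron. Both
results come from a lower bound, in terms of the Lobachevsky function, for the
dimer partition function of an arbitrary weighted planar bipartite graph.
We also bound the volume of a hyperbolic polyhedron by the number of spanning
trees of its skeleton, and the Kashaev invariant of an alternating knot by a
power of its determinant.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The van der Waerden problem}

Let $G$ be a finite bipartite graph with $n$ black and $n$ white vertices.
Multiple edges are allowed. Given weights $w_e>0$ on its edges, the
\emph{dimer partition function} is
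$$
Z(G,w)=\sum_{M}\prod_{e\in M}w_e,
$$
where $M$ runs over the perfect matchings of $G$. We write $Z(G)$ when all
weights are $1$. A nonnegative square matrix $A$ defines a weighted bipartite
graph, its \emph{support}, with one edge for each nonzero entry. The partition
function of this graph is the permanent of $A$.

The van der Waerden problem asks how small $Z$ can be when the weights are
evenly distributed among the vertices. For general graphs it has two
classical answers.
\begin{itemize}
\item
If $A$ is doubly stochastic, then $\per A\ge n!/n^n\ge e^{-n}$. This is the
theorem of Egorychev \cite{Eg} and Falikman \cite{Fa}.
\item
If $G$ is $k$-regular, then $Z(G)\ge\big((k-1)^{k-1}/k^{k-2}\big)^n$. This is due
to Voorhoeve \cite{Vo} for $k=3$ and to Schrijver \cite{Sc} for all $k$.
The base is optimal \cite{SV}. It is $4/3$ for $k=3$ and $27/16$ for $k=4$.
\end{itemize}
Both exponential bounds are contained in an inequality of Gurvits \cite{Gu}.
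A \emph{fractional perfect matching} of $G$ is a function $p$ from the edges
to $[0,1]$ with $\sum_{e\ni v}p_e=1$ at every vertex $v$. For every such $p$,
\begin{equation}\label{eq.bethe}
\log Z(G,w)\ge\sum_e\Big(p_e\log w_e-p_e\log p_e+(1-p_e)\log(1-p_e)\Big).
\end{equation}

The examples which show that these bounds are optimal are complete bipartite
graphs and random regular graphs. They are far from planar, whereas the dimer
model is mostly studied on planar graphs. This suggests the following.

\begin{question}\label{que.main}
What are the optimal bases for doubly stochastic matrices with planar support,
and for planar cubic bipartite graphs?
\end{question}

Csikv\'ari \cite{Cs} showed that short cycles force an exponential gain over
Schrijver's bound in vertex-transitive graphs. Exact growth rates are known
for many periodic lattices \cite{Kas,CoKP,Ke}. We know of no earlier
inequality that holds for all planar bipartite graphs and is sharp on the
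honeycomb or the square lattice.

\subsection{Lower bounds for planar graphs}

Our answer to Question \ref{que.main} uses the \emph{Lobachevsky function}
$$
\La(x)=-\int_0^x\log|2\sin t|\,dt .
$$
The regular ideal tetrahedron and octahedron have hyperbolic volumes
$$
v_3=3\La(\pi/3)=2\La(\pi/6)=1.01494\ldots,\qquad v_8=8\La(\pi/4)=3.66386\ldots
$$

\begin{theorem}\label{thm.perm}
If $A$ is a doubly stochastic $n\times n$ matrix with planar support, then
$$
\per A\ \ge\ \Big(\tfrac14\,e^{v_8/2\pi}\Big)^n=(0.4479\ldots)^n .
$$
\end{theorem}

\begin{theorem}\label{thm.regular}
If $G$ is a planar $k$-regular bipartite graph with $2n$ vertices, then
$$
Z(G)\ \ge\ \exp\Big(\frac{kn}{\pi}\,\La\Big(\frac{\pi}{k}\Big)\Big).
$$
The base is $e^{v_3/\pi}=1.3813\ldots$ for $k=3$, and
$e^{v_8/2\pi}=1.7916\ldots$ for $k=4$.
\end{theorem}

Both theorems are consequences of a planar counterpart of \eqref{eq.bethe}.

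\begin{theorem}\label{thm.main}
For every planar bipartite graph $G$, all positive weights $w$ and every
fractional perfect matching $p$ of $G$,
\begin{equation}\label{eq.main}
\log Z(G,w)\ \ge\ \sum_e\Big(p_e\log w_e+\frac1\pi\La(\pi p_e)\Big).
\end{equation}
\end{theorem}

The right hand side of \eqref{eq.main} is not new. For periodic isoradial
graphs with critical weights, it is the expression that Kenyon \cite{Ke} found
for the normalized logarithmic determinant of the Kasteleyn operator. For the
square lattice it appears in the work of Cohn, Kenyon and Propp \cite{CoKP}.
Theorem \ref{thm.main} says that this formula persists as an inequality for
every planar bipartite graph.

In turn, Theorem \ref{thm.main} is the limit of a finite statement.
Fix $N\ge1$. An \emph{$N$-multiweb} in $G$ is a function $m$ from the edges to
$\{0,\dots,N\}$ with $\sum_{e\ni v}m_e=N$ at every vertex. Let $c(G,m)$ be the
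number of $N$-tuples of perfect matchings in which each edge $e$ occurs
exactly $m_e$ times. Thus
\begin{equation}\label{eq.power}
Z(G,w)^N=\sum_m c(G,m)\prod_e w_e^{m_e}.
\end{equation}
For $0\le j\le N$ put
$$
\{j\}!=\prod_{i=1}^{j}2\sin\frac{\pi i}{N+1}.
$$

\begin{theorem}\label{thm.finite}
For every $N$-multiweb $m$ in a planar bipartite graph $G$ with $2n$ vertices,
$$
c(G,m)\ \ge\ \frac{(N+1)^n}{\prod_e\{m_e\}!}.
$$
\end{theorem}

\subsection{Optimality, and hyperbolic volume}

The next result completes the answer to Question \ref{que.main}.

\begin{theorem}\label{thm.sharp}
The base in Theorem \ref{thm.perm} cannot be increased. Neither can the bases
for $k=3$ and $k=4$ in Theorem \ref{thm.regular}. For $k=3$ this remains true
if multiple edges are forbidden.
\end{theorem}

The volumes in these constants point to a problem in knot theory.
Champanerkar, Kofman and Purcell \cite{CKP1} conjectured that every hyperbolic
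alternating knot satisfies
\begin{equation}\label{eq.voldet}
\Vol(S^3-K)<2\pi\log\det K .
\end{equation}
This \emph{Vol-Det Conjecture} has been verified for several families; see
\cite{Bu,CKL}. For a connected $4$-valent plane graph $D$, let $\tau(D)$ be the
number of spanning trees of either of its checkerboard graphs. If $D$ is the
projection of an alternating diagram of $K$, then $\det K=\tau(D)$.

We do not prove \eqref{eq.voldet}. We prove its analogues for polyhedra and
for quantum invariants.

\begin{theorem}\label{thm.poly}
{\rm(a)} If $R$ is a right-angled ideal hyperbolic polyhedron with
$1$-skeleton $D$, then
$$
2\Vol(R)+v_8\ \le\ 2\pi\log\tau(D).
$$
{\rm(b)} If the $1$-skeleton of a compact convex hyperbolic polyhedron $P$ has
$\tau$ spanning trees, then $\Vol(P)<\pi\log\tau$.
\end{theorem}

The quantity $2\Vol(R)$ in (a) is the \emph{right-angled volume} of the
alternating link with projection $D$, studied in \cite{CKP2}.

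Let $\langle K\rangle_r$ be the Kashaev invariant of $K$ \cite{Ka1}. It is the
value of the normalized $r$th colored Jones polynomial at $e^{2\pi i/r}$
\cite{MM}.

\begin{theorem}\label{thm.kashaev}
If a knot $K$ has a diagram with projection $D$, then for all $r\ge2$
$$
|\langle K\rangle_r|\ \le\ \tau(D)^{r-1}.
$$
In particular $|\langle K\rangle_r|\le(\det K)^{r-1}$ when $K$ is alternating.
\end{theorem}

Kashaev's volume conjecture \cite{Ka2} predicts that
$\frac{2\pi}{r}\log|\langle K\rangle_r|$ tends to $\Vol(S^3-K)$. Hence a
hyperbolic alternating knot that satisfies the volume conjecture also
satisfies the non-strict form of \eqref{eq.voldet}.

\subsection{The main ideas}

The method comes from the work of Garoufalidis and L\^e on the volume
conjecture \cite{GL}. They bound a quantum invariant on the unit circle by its
$l^1$-norm, the sum of the absolute values of its coefficients, and they
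estimate this norm by counting. They also use the fact that quantum factorials
at roots of unity grow at a rate given by $\La$. Their goal is an upper bound
for a value at a root of unity.

We read the same inequality in the other direction. We construct a Laurent
polynomial whose $l^1$-norm is the number $c(G,m)$ that we want to bound, and
whose value at one root of unity is an explicit ratio of quantum factorials.
The value is then a lower bound for the count.

The polynomial is a version of the state sum of Murakami, Ohtsuki and Yamada
for $\mathfrak{sl}_N$ webs \cite{MOY}. The link between webs and $N$-tuples of
dimer covers is developed in \cite{FLL,DKS}, and with the parameter $q$ in
\cite{DKOPT}. The root of unity is $e^{\pi i/(N+1)}$. It corresponds to
$\mathrm{SU}(N)$ at level one, where all simple objects are known to be
invertible, and this explains why a product formula exists.

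Our proof of that formula, in Section \ref{sec.finite}, is elementary.
Following the ladder presentation of webs by Cautis, Kamnitzer and Morrison
\cite{CKM}, we encode a planar graph as a word in raising and lowering
operators. We then evaluate this word in two different modules.

In Section \ref{sec.estimates} we let $N$ tend to infinity and obtain Theorems
\ref{thm.perm}--\ref{thm.main}. Section \ref{sec.volume} contains the proofs of
Theorems \ref{thm.poly} and \ref{thm.kashaev}. The extremal examples are
treated in the appendix.

\section{Proof of Theorem \ref{thm.finite}}\label{sec.finite}

\subsection{A reduction of Theorem \ref{thm.finite}}

Throughout this section
$$
q=e^{\pi i/(N+1)},\qquad [a]=\frac{q^a-q^{-a}}{q-q^{-1}},\qquad
[a]!=[1][2]\cdots[a],\qquad \qbinom{a}{b}=\frac{[a]!}{[b]!\,[a-b]!},
$$
where factorials are used only for $0\le b\le a\le N$. We have $[0]=[N+1]=0$,
and $[a]=[N+1-a]>0$ for $1\le a\le N$. It follows that
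\begin{equation}\label{eq.reflect}
[a]!\,[N-a]!=[N]!\qquad(0\le a\le N).
\end{equation}

\begin{proposition}\label{prop.identity}
Let $m$ be an $N$-multiweb in a planar bipartite graph $G$. There are integers
$d(\mathbf M)$, one for each tuple $\mathbf M$ counted by $c(G,m)$, such that
\begin{equation}\label{eq.identity}
\sum_{\mathbf M}q^{d(\mathbf M)}
=\prod_v\Big(\frac{[N]!}{\prod_{e\ni v}[m_e]!}\Big)^{1/2}.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm.finite}]
The Laurent polynomial $\sum_{\mathbf M}t^{d(\mathbf M)}$ has $l^1$-norm
$c(G,m)$, and $|q|=1$. So $c(G,m)$ is at least the right hand side of
\eqref{eq.identity}, which is $([N]!)^n/\prod_e[m_e]!$. Since
$\sum_em_e=nN$, this ratio does not change if every $[j]!$ is replaced by
$\{j\}!=(2\sin\frac{\pi}{N+1})^j\,[j]!$. Finally $\{N\}!=N+1$.
\end{proof}

The rest of the section proves Proposition \ref{prop.identity}.

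\subsection{Two modules}

Fix $s\ge2$. We think of $1,\dots,s$ as \emph{sites} on a line. For $1\le i<s$
let $\alpha_i\in\BZ^s$ have entry $1$ at site $i$, entry $-1$ at site $i+1$, and
entry $0$ elsewhere.

\begin{definition}
A \emph{module} is a complex vector space $W=\bigoplus_{a\in\BZ^s}W_a$ with
operators $E_i,F_i$ for $1\le i<s$, such that $E_iW_a\subset W_{a+\alpha_i}$,
$F_iW_a\subset W_{a-\alpha_i}$, and
\begin{equation}\label{eq.comm}
E_iF_j-F_jE_i=\delta_{ij}\,[a_i-a_{i+1}]\qquad\text{on }W_a .
\end{equation}
We call $a$ the \emph{weight} of $W_a$, and $a_i$ the \emph{label} of site $i$.
\end{definition}

\begin{lemma}\label{lem.universal}
Let $X$ be a word in the letters $E_i,F_i$ that preserves weights, and let
$\lambda\in\BZ^s$. There is a number $\chi$ such that $Xu=\chi u$ for every
module $W$ and every $u\in W_\lambda$ that is killed by all the $E_i$.
\end{lemma}

\begin{proof}
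We use induction on the length of $X$, and then on the number of pairs of
letters in which an $E$ stands to the left of an $F$. The empty word has
$\chi=1$. If the rightmost letter is an $E$, then $\chi=0$. Otherwise $X$ ends
in an $F$. Since it preserves weights, it also contains an $E$, so it contains
a subword $E_iF_j$. By \eqref{eq.comm}, we may replace this subword by $F_jE_i$
at the cost of adding a multiple of a shorter weight-preserving word. The
multiple depends only on $X$ and $\lambda$.
\end{proof}

\emph{The subset module $\calS$.} Let $\Omega=\{1,\dots,N\}$ be a set of
\emph{colors}. The module $\calS$ has a basis of tuples $(A_1,\dots,A_s)$ of
subsets of $\Omega$. Such a tuple has weight $(|A_1|,\dots,|A_s|)$. For a color
$c$, put $h_i(c)=\mathbf 1_{c\in A_i}-\mathbf 1_{c\in A_{i+1}}$. Define
\begin{align*}
E_i(A_1,\dots,A_s)&=\sum_{c:\,h_i(c)=-1}q^{\sum_{c'>c}h_i(c')}\,
(\text{move $c$ from $A_{i+1}$ to $A_i$}),\\
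F_i(A_1,\dots,A_s)&=\sum_{c:\,h_i(c)=1}q^{-\sum_{c'<c}h_i(c')}\,
(\text{move $c$ from $A_i$ to $A_{i+1}$}).
\end{align*}

\begin{lemma}\label{lem.S}
$\calS$ is a module. For $0\le r\le N$, the operator $E_i^r/[r]!$ sends a basis
vector to the sum over all ways of moving $r$ colors of $A_{i+1}\setminus A_i$
from $A_{i+1}$ to $A_i$. Each way occurs with a coefficient that is a power of
$q$. The same holds for $F_i^r/[r]!$, with $i$ and $i+1$ exchanged.
\end{lemma}

\begin{proof}
First suppose that there is only one color. Then $E_iF_i-F_iE_i=h_i=[h_i]$. For
$|i-j|=1$ both $E_iF_j$ and $F_jE_i$ vanish, since the two operators either
empty the same site or fill the same site. For $|i-j|>1$ they commute. So
\eqref{eq.comm} holds.

In general, $\calS$ is the tensor product of $N$ copies of this space, with the
action given by the usual coproduct
$$
E_i\mapsto E_i\otimes K_i+1\otimes E_i,\qquad
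F_i\mapsto F_i\otimes1+K_i^{-1}\otimes F_i .
$$
Here $K_i$ acts on $W_a$ by $q^{a_i-a_{i+1}}$. This coproduct preserves
\eqref{eq.comm}. Indeed, the mixed terms cancel because
$E_iK_j^{-1}\otimes K_iF_j=K_j^{-1}E_i\otimes F_jK_i$, and the remaining terms
add up to $\delta_{ij}(K_i\otimes K_i-K_i^{-1}\otimes K_i^{-1})/(q-q^{-1})$.

Now fix $r$ colors to be moved by $E_i^r$. They can be moved in $r!$ orders.
Each pair of them contributes $q$ or $q^{-1}$, according to which of the two
is moved first. The other colors contribute a power of $q$ that does not depend
on the order. The sum over all orders is therefore $[r]!$ times a power of $q$.
The argument for $F_i$ is the same.
\end{proof}

\emph{The oscillator module $\calO$.} This is a truncation of the familiar
$q$-oscillator representation \cite{Ha}. It has one basis vector $|a\rangle$ of
each weight $a\in\{0,\dots,N\}^s$. Define
$$
b_i|a\rangle=\sqrt{[a_i]}\;|\dots,a_i-1,\dots\rangle,\qquad
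b_i^*|a\rangle=\sqrt{[a_i+1]}\;|\dots,a_i+1,\dots\rangle .
$$
These formulas make sense at $a_i=0$ and $a_i=N$ because $[0]=[N+1]=0$. This
is where the choice of $q$ enters. Put
$$
E_i=b_i^*b_{i+1},\qquad F_i=b_ib_{i+1}^* .
$$

\begin{lemma}\label{lem.O}
$\calO$ is a module. The operator $E_i^r/[r]!$ changes the labels $(a,b)$ at
the sites $i,i+1$ to $(a+r,b-r)$, with coefficient
$$
\qbinom{a+r}{r}^{1/2}\qbinom{b}{r}^{1/2},
$$
provided that $a+r\le N$ and $r\le b$. The operator $F_i^r/[r]!$ makes the
reverse change with the same coefficient.
\end{lemma}

\begin{proof}
Operators at different sites commute. If $i\ne j$ and $E_i,F_j$ involve a common
site, then they involve the same operator at that site, so they commute. For
$i=j$, the commutator acts on $|a\rangle$ by
$$
[a_i][a_{i+1}+1]-[a_i+1][a_{i+1}]=[a_i-a_{i+1}].
$$
The formula for $E_i^r/[r]!$ follows from the definition, and $F_i$ is the
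transpose of $E_i$.
\end{proof}

\subsection{Four moves}

A change of the labels at two adjacent sites that preserves their sum
determines an operator $E_i^r/[r]!$ or $F_i^r/[r]!$ in every module. We need the
following changes, where $a,b\ge0$ and $a+b\le N$:
\begin{align*}
\text{\emph{merge}:}&\quad (a,b)\to(a+b,0), &
\text{\emph{split}:}&\quad\text{its reverse},\\
\text{\emph{co-merge}:}&\quad (N-a,N-b)\to(N,N-a-b), &
\text{\emph{co-split}:}&\quad\text{its reverse}.
\end{align*}

In $\calO$, each of the four moves has coefficient $\qbinom{a+b}{a}^{1/2}$. For
a merge this is Lemma \ref{lem.O} with $r=b$. For a co-merge, use $r=a$ and
note that \eqref{eq.reflect} gives
$$
\qbinom{N}{a}=1,\qquad \qbinom{N-b}{a}=\qbinom{a+b}{a}.
$$

In $\calS$ the moves act as follows, by Lemma \ref{lem.S}. We write $A^c$ for
$\Omega\setminus A$, and we omit a power of $q$ from each term.
\begin{itemize}
\item
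A merge sends $(A,B)$ to $(A\cup B,\emptyset)$ if $A\cap B=\emptyset$, and to
$0$ otherwise.
\item
A co-merge sends $(A^c,B^c)$ to $(\Omega,(A\cup B)^c)$ if $A\cap B=\emptyset$,
and to $0$ otherwise.
\item
A split sends $(C,\emptyset)$ to $\sum(A,B)$, and a co-split sends
$(\Omega,C^c)$ to $\sum(A^c,B^c)$. Both sums are over the partitions
$C=A\sqcup B$ with $|A|=a$ and $|B|=b$.
\end{itemize}

Taking $a=0$ or $b=0$, we see that a site with label $0$ or $N$ can be
exchanged with either of its neighbors. Such an exchange has coefficient $1$ in
$\calO$. In $\calS$ it exchanges the two subsets and multiplies by a power of
$q$.

\subsection{Proof of Proposition \ref{prop.identity}}

Draw $G$ in the plane so that the vertices have distinct heights and the height
is strictly monotone along each edge. For instance, take a generic straight-line
drawing of the underlying simple graph, and replace multiple edges by nearby
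arcs.

Let $s=2\ell$ with $\ell$ large, and let $\lambda=(N,\dots,N,0,\dots,0)$, with
$\ell$ entries of each kind. In both $\calS$ and $\calO$, the weight space of
$\lambda$ is spanned by a single basis vector $u$, and every $E_i$ kills $u$.

We sweep a horizontal line upwards across $G$ and apply moves to $u$. At each
height between vertices, the edges that meet the line are represented by
\emph{active} sites, in the same left-to-right order. The labels follow these
rules.
\begin{itemize}
\item
An edge $e$ whose lower end is black has label $m_e$. In $\calS$, we write the
subset at its site as $S_e$.
\item
An edge $e$ whose lower end is white has label $N-m_e$. In $\calS$, we write the
subset at its site as $S_e^c$.
\item
Every other site is \emph{idle} and has label $0$ or $N$.
\end{itemize}
In both cases $|S_e|=m_e$. Idle sites can be brought to any position by
exchanges. Since $\ell$ is large, idle sites of both kinds are always available.

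Suppose that the line reaches a vertex $v$. By planarity, the edges arriving at
$v$ from below are consecutive among the active sites, and the edges leaving
$v$ upwards take their place. Let $t$ be the sum of $m_e$ over the arriving
edges.

If $v$ is black, the arriving edges have labels $N-m_e$. Co-merge them one after
another, which gives one site with label $N-t$ and some idle sites. If no edge
arrives, use instead an idle site with label $N$, placed at the position of $v$.
Then split this site repeatedly into sites with the labels $m_e$ of the leaving
edges. If no edge leaves, then $t=N$, and the site becomes idle.

If $v$ is white, the arriving edges have labels $m_e$. Merge them into one site
with label $t$, or use an idle site with label $0$ if no edge arrives. Then
co-split this site into sites with the labels $N-m_e$ of the leaving edges.
If no edge leaves, the site has label $N$ and becomes idle.

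In either case, the total coefficient of these moves in $\calO$ is
\begin{equation}\label{eq.vertex}
\Big(\frac{[t]!}{\prod_{e\text{ arriving}}[m_e]!}\cdot
\frac{[N-t]!}{\prod_{e\text{ leaving}}[m_e]!}\Big)^{1/2}
=\Big(\frac{[N]!}{\prod_{e\ni v}[m_e]!}\Big)^{1/2},
\end{equation}
by \eqref{eq.reflect}. In $\calS$, the moves give $0$ unless the sets $S_e$ of
the arriving edges are disjoint. If they are disjoint, the moves give the sum
over all choices of sets $S_e$ for the leaving edges such that the sets at $v$
partition $\Omega$. Each choice occurs once, with a power of $q$ as its
coefficient.

Above the highest vertex all sites are idle. The sum of the labels has not
changed, so further exchanges restore the weight $\lambda$. The composite $X$
of all our moves is a constant multiple of a weight-preserving word in the
$E_i,F_i$.

In $\calO$, the operator $X$ multiplies $u$ by the product of the numbers
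\eqref{eq.vertex}. In $\calS$, it multiplies $u$ by a sum of powers of $q$. That
sum has one term for each family $(S_e)$ with $|S_e|=m_e$ that partitions
$\Omega$ at every vertex. Such families correspond bijectively to the tuples
counted by $c(G,m)$, through $M_c=\{e:c\in S_e\}$. The two multipliers are equal
by Lemma \ref{lem.universal}, and this is \eqref{eq.identity}.
\qed

\begin{remark}
Take $N=3$ and $m_e=1$ for all $e$. Theorem \ref{thm.finite} then says that a
planar cubic bipartite graph with $2n$ vertices has at least $2^{n/2}$ proper
edge colorings with three colors.
\end{remark}

\section{Some estimates}\label{sec.estimates}

\subsection{Quantum factorials}

The following estimate is the one used in \cite[Section 4.1]{GL}. We include a
short proof.

\begin{lemma}\label{lem.lob}
Uniformly for $0\le j\le N$,
$$
\log\{j\}!=-\frac{N+1}{\pi}\,\La\Big(\frac{\pi j}{N+1}\Big)+O(\log(N+1)).
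$$
\end{lemma}

\begin{proof}
We may assume that $j\ge1$. Put $\varphi(x)=\log\big(2\sin\frac{\pi x}{N+1}\big)$.
The left hand side is $\sum_{i=1}^j\varphi(i)$, and the main term on the right
is $\int_0^j\varphi$. On $[1,N]$ the function $\varphi$ increases and then
decreases, and it is $O(\log(N+1))$. Hence its total variation there is
$O(\log(N+1))$. This variation bounds
$|\sum_{i=2}^j\varphi(i)-\int_1^j\varphi|$. The remaining terms $\varphi(1)$ and
$\int_0^1\varphi$ are also $O(\log(N+1))$.
\end{proof}

\subsection{Proof of Theorem \ref{thm.main}}

The fractional perfect matchings form a rational polytope, and the right hand
side of \eqref{eq.main} is continuous in $p$. So we may assume that $p$ is
rational. Let $N$ run over the multiples of a common denominator of the $p_e$.
Then $m=Np$ is an $N$-multiweb. Keep only this term in \eqref{eq.power}, and
apply Theorem \ref{thm.finite} and Lemma \ref{lem.lob}. We obtain
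$$
N\log Z(G,w)\ge N\sum_ep_e\log w_e
+\frac{N+1}{\pi}\sum_e\La\Big(\frac{\pi Np_e}{N+1}\Big)-O(\log(N+1)),
$$
where the implied constant depends only on $G$. Divide by $N$ and let
$N\to\infty$.
\qed

\subsection{Proof of Theorems \ref{thm.perm} and \ref{thm.regular}}

For Theorem \ref{thm.regular}, apply Theorem \ref{thm.main} with $w_e=1$ and
$p_e=1/k$ on each of the $kn$ edges.

For Theorem \ref{thm.perm}, take both $w_e$ and $p_e$ to be the entry of $A$
that corresponds to $e$. This gives
$$
\log\per A\ge\sum_eg(p_e),\qquad g(x)=x\log x+\frac1\pi\La(\pi x).
$$
The function $g$ is continuous on $[0,1]$, and $g(0)=0$. It is convex, because
$$
g''(x)=\frac1x-\pi\cot\pi x>0\qquad(0<x<1).
$$
The support of $A$ is a simple planar bipartite graph with $2n$ vertices, so it
has at most $4n$ edges. Add zeros to the list of the $p_e$ until it has $4n$
terms. Their mean is $1/4$, and Jensen's inequality gives
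$$
\sum_eg(p_e)\ge4n\,g(1/4)=n\Big(\log\frac14+\frac{v_8}{2\pi}\Big).
$$
\qed

\section{Hyperbolic volume and spanning trees}\label{sec.volume}

\subsection{Kauffman states}

Let $D$ be a connected $4$-valent plane graph with $n\ge1$ vertices. It has
$n+2$ faces. Discard the two faces on either side of some edge. Form a planar
bipartite graph $G_D$ on the $n$ vertices and the $n$ remaining faces, with one
edge for each corner at which a remaining face meets a vertex. The perfect
matchings of $G_D$ are the \emph{Kauffman states} of $D$. They are in bijection
with the spanning trees of a checkerboard graph \cite{Kau}. Thus
\begin{equation}\label{eq.states}
Z(G_D)=\tau(D),
\end{equation}
whichever pair of adjacent faces was discarded.

\subsection{Proof of Theorem \ref{thm.poly}}

For (a), place a vertex $v_0$ of $R$ at infinity in the upper half-space model.
The four faces $f_1,\dots,f_4$ at $v_0$, listed in cyclic order, are vertical.
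We call the other faces \emph{lower} faces. Let $v_i$ be the second end of the
edge $f_i\cap f_{i+1}$, with indices taken modulo $4$.

The polyhedron $R$ is the union of the cones from $v_0$ over its lower faces.
For an edge $e$ of a lower face $f$, let $\phi_{f,e}$ be the dihedral angle of
the cone over $f$ along $e$. We use the standard formulas for a cone from an
ideal point over an ideal polygon \cite[Chapter 7]{Th}: the angles
$\phi_{f,e}$ along the base add up to $\pi$, and the volume is
$\sum_e\La(\phi_{f,e})$. Hence
\begin{equation}\label{eq.cones}
\Vol(R)=\sum_{f\text{ lower}}\ \sum_{e\subset f}\La(\phi_{f,e}).
\end{equation}
An edge $e$ that does not end at $v_0$ lies in one or two lower faces. The
corresponding angles $\phi_{f,e}$ add up to the dihedral angle $\pi/2$ of $R$.
In particular all these angles lie in $[0,\pi/2]$, where $\La$ is concave.

Define a planar bipartite graph $G'$ as follows. Its black vertices are the
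vertices of $R$ other than $v_0$. Its white vertices are the lower faces,
together with one extra vertex $*$ placed at $v_0$. Join each lower face to its
own vertices, and join $*$ to $v_1,\dots,v_4$. If $e,e'$ are the two edges of a
lower face $f$ at a vertex $v$, put
$$
p_{fv}=\frac{\phi_{f,e}+\phi_{f,e'}}{2\pi}.
$$
Put $p=1/4$ on the four edges at $*$.

The sum of $p$ at each white vertex is $1$. At a black vertex $v$, each edge of
$R$ that joins $v$ to a vertex other than $v_0$ contributes $1/4$. There are
four such edges unless $v$ is one of the $v_i$. In that case there are three,
and the edge to $*$ supplies the rest. So $p$ is a fractional perfect matching.
By Theorem \ref{thm.main}, the concavity of $\La$, and \eqref{eq.cones},
$$
\pi\log Z(G')\ge\sum_{f,v}\La(\pi p_{fv})+4\La(\pi/4)\ge\Vol(R)+\frac{v_8}{2}.
$$

It remains to show that $Z(G')\le\tau(D)$. Let $Z_i$ be the number of perfect
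matchings of $G'$ in which $*$ is matched to $v_i$. Consider the Kauffman states
with $f_1$ and $f_2$ discarded. Among them are the states that match $v_0$ to
$f_3$ and match $f_4$ to $v_3$ or $v_4$. There are also the states that match
$v_0$ to $f_4$ and match $f_3$ to $v_2$ or $v_3$. By \eqref{eq.states},
$$
\tau(D)\ge Z_2+2Z_3+Z_4 .
$$
Discarding $f_3$ and $f_4$ instead gives $\tau(D)\ge Z_4+2Z_1+Z_2$. The average of
the two inequalities is $\tau(D)\ge Z(G')$. This proves (a).

For (b), let $\Gamma$ be the $1$-skeleton of $P$. Belletti \cite{Be} proved that
$\Vol(P)$ is at most the volume of the \emph{rectification} of $\Gamma$. This is
the right-angled ideal polyhedron whose $1$-skeleton $D$ is the medial graph of
$\Gamma$. Since $\Gamma$ is a checkerboard graph of $D$, part (b) follows from
part (a).
\qed

\subsection{Proof of Theorem \ref{thm.kashaev}}

Put $N=r-1$. We may assume that the diagram has $n\ge1$ crossings. We use the
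state sum for $\langle K\rangle_r$ given by Kashaev's $R$-matrix
\cite{Ka1,MM}, in the form described in \cite{Yo2} and \cite[Section 2]{Oh}.

Cut one edge of the diagram to obtain a long knot. Arrange it so that both ends,
and both strands at every crossing, point downwards. Divide it into arcs at the
crossings and at the local extrema of the height. Label the arcs by elements of
$\BZ/r$, with label $0$ on the two ends. Suppose that a crossing has labels
$i,j$ at the upper left and upper right, and labels $k,l$ at the lower left and
lower right. Give its top, right, bottom and left corners the values
$$
i-j,\qquad j-l,\qquad l-k-1,\qquad k-i,
$$
each represented in $\{0,\dots,N\}$. We denote the value of a corner $e$ by
$m_e$.

The knot passes each local extremum in one of two horizontal directions. One of
these directions is fixed by convention, and the extrema passed in that
direction are called \emph{shifted}. A labeling is \emph{admissible} if the
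following conditions hold.
\begin{itemize}
\item
The four values at each crossing add up to $N$.
\item
The two labels at an unshifted extremum are equal.
\item
The right label minus the left label is $1$ at a shifted maximum, and $-1$ at a
shifted minimum.
\end{itemize}
The state sum expresses $\langle K\rangle_r$ as a sum over admissible labelings,
in which each term has absolute value
\begin{equation}\label{eq.kashaevterm}
\frac{(N+1)^n}{\prod_e\{m_e\}!}.
\end{equation}
The next lemma is an observation of Yokota \cite{Yo1}.

\begin{lemma}\label{lem.faces}
For an admissible labeling, the values in each bounded region add up to $N$, and
the values in the two unbounded regions are $0$.
\end{lemma}

\begin{proof}
Walk around a bounded region $f$, keeping $f$ on the left. At a corner, $m_e$ is
congruent to the label before the corner minus the label after it, with an extra
$-1$ at the bottom corner of a crossing. Let $\beta$ be the number of bottom
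corners that belong to $f$.

At a local extremum of the knot, put $\kappa=1$ if $f$ lies below a maximum or
above a minimum, and $\kappa=-1$ otherwise. Put $\epsilon=1$ if the extremum is
shifted, and $\epsilon=-1$ otherwise. The label before the extremum minus the
label after it is $\kappa(1+\epsilon)/2$. All these differences of labels add
up to zero, so
$$
\sum_{e\text{ in }f}m_e\equiv-\beta-\frac12\sum\kappa-\frac12\sum\kappa\epsilon
\pmod r .
$$

The walk begins to follow the orientation of the knot at each bottom corner,
and stops following it at each top corner. So $f$ also has $\beta$ top corners.
Since $f$ is a disc, counting the extrema of the height on its boundary gives
$2\beta+\sum\kappa=2$. Up to one overall sign, $\kappa\epsilon$ is $+1$ where the
walk passes from a downward arc of the knot to an upward arc, and $-1$ where it
does the opposite. No such change occurs at a crossing, so
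$\sum\kappa\epsilon=0$.

Thus the sum of the values in $f$ is congruent to $-1$, and so it is at least
$N$. There are $n$ bounded regions, and the sum of all the values is $nN$. The
lemma follows.
\end{proof}

By Lemma \ref{lem.faces}, an admissible labeling defines an $N$-multiweb $m$ in
$G_D$. It is determined by $m$, since the diagram is connected and its ends have
label $0$. By \eqref{eq.kashaevterm}, Theorem \ref{thm.finite},
\eqref{eq.power} and \eqref{eq.states},
$$
|\langle K\rangle_r|\le\sum_m\frac{(N+1)^n}{\prod_e\{m_e\}!}
\le\sum_mc(G_D,m)=\tau(D)^{N}.
$$
\qed

\appendix

\section{The honeycomb and the square lattice}

Here we prove Theorem \ref{thm.sharp}, using two families of graphs on the
sphere.
\begin{itemize}
\item
Divide each face of an octahedron into $j^2$ triangles, and let $H_j$ be the
dual graph. It is simple and cubic. Six of its faces are squares, and the others
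are hexagons.
\item
Glue two $j\times j$ square grids along their boundaries, and let $Q_j$ be the
dual graph. It is $4$-regular. Four of its faces are bigons, and the others are
squares.
\end{itemize}
All faces have even length, so both graphs are bipartite. We write $2n$ for the
number of vertices in either case.

\begin{proposition}\label{prop.lattices}
As $j\to\infty$,
$$
\frac1n\log Z(H_j)\to\frac{v_3}{\pi},\qquad
\frac1n\log Z(Q_j)\to\frac{v_8}{2\pi}.
$$
\end{proposition}

\begin{proof}
Theorem \ref{thm.regular} gives the lower bounds. For the upper bounds we use
Kasteleyn's theorem \cite{Kas}. One can put signs on the edges so that the
product of the signs around each face of length $2k$ is $(-1)^{k+1}$. The signed
$n\times n$ adjacency matrix $B$ between black and white vertices then satisfies
$Z=|\det B|$.

Let $\mu_j$ be the probability measure given by the eigenvalues of $BB^T$. It is
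supported in $[0,16]$, and
$$
\frac1n\log Z=\frac12\int\log x\,d\mu_j(x).
$$
The $\ell$th moment $\frac1n\tr(BB^T)^\ell$ of $\mu_j$ is the average, over the
black vertices, of the signed number of closed walks of length $2\ell$.

Fix $\ell$. For all but a bounded number of black vertices, these walks stay in
a simply connected piece of the honeycomb or of the square lattice. On such a
piece, the sign of a closed walk is determined by the products of the signs
around the faces. So we may use the standard periodic signs, whose Fourier
symbols are
$$
P(x,y)=1+x+y\qquad\text{and}\qquad P(x,y)=1+x+y-xy,
$$
respectively. It follows that the $\ell$th moment of $\mu_j$ converges to the
mean of $|P|^{2\ell}$ over the torus $|x|=|y|=1$. Hence $\mu_j$ converges weakly
to the distribution of $|P|^2$.

The logarithm is upper semicontinuous and bounded above on $[0,16]$. Therefore
$\limsup\frac1n\log Z$ is at most the mean of $\log|P|$ over the torus. By
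Jensen's formula in the variable $y$, the two means are
\begin{align*}
\frac1{2\pi}\int_0^{2\pi}\log\max(|1+e^{it}|,1)\,dt
&=\frac2\pi\int_{\pi/6}^{\pi/2}\log(2\sin u)\,du=\frac{v_3}{\pi},\\
\frac1{2\pi}\int_0^{2\pi}\log\max(|1+e^{it}|,|1-e^{it}|)\,dt
&=\frac4\pi\int_{\pi/4}^{\pi/2}\log(2\sin u)\,du=\frac{v_8}{2\pi}.
\end{align*}
\end{proof}

Proposition \ref{prop.lattices} shows that Theorem \ref{thm.regular} is optimal
for $k=3$ and $k=4$. Now divide the adjacency matrix between the black and white
vertices of $Q_j$ by $4$. The result is doubly stochastic, has planar support,
and has permanent $4^{-n}Z(Q_j)$. So Theorem \ref{thm.perm} is optimal as well.
This completes the proof of Theorem \ref{thm.sharp}.

\end{document}
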